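# Steiner Tree and Steiner Forest Below Factor 2 in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how fast Steiner Tree and Steiner Forest can be approximated in general graphs. For both problems, a factor of essentially 2 has long been achievable in near-linear time. The best known ratios, $\ln 4+\varepsilon$ for trees and $1.994$ for forests, come from algorithms that enumerate all small sets of terminals, and their runtimes are polynomials of enormous degree. We show that this enumeration can be avoided. For all fixed $\varepsilon,\gamma>0$, we give a randomized $(\ln 4+\varepsilon)$-approximation for Steiner Tree that runs in $O(m^{1+\gamma})$ time on graphs with $m$ edges. For Steiner Forest with demand set $D$, we give a randomized $1.99$-approximation that runs in $O((m+|D|)^{1+\gamma})$ time, which also improves the best ratio known in polynomial time. To our knowledge, these are the first almost-linear time algorithms with a constant ratio below 2 for either problem.

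## 1 Introduction

An instance of Steiner Forest consists of a graph $G=(V,E)$ with $n$ vertices, $m$ edges and positive edge weights, and a set $D$ of vertex pairs called *demands*. The ends of the demands form the set $R$ of *terminals*. The task is to find a cheapest subgraph containing a path between the two ends of every demand. If all terminals must be connected to each other, we obtain Steiner Tree. Both problems are APX-hard [8].

Our starting point is the work of Feldmann and Lampis [12] on graphs of treewidth $k$. They took the approximation scheme of Bateni, Hajiaghayi and Marx [4], which runs in $n^{O(k^2/\varepsilon)}$ time, and moved both $k$ and $\varepsilon$ out of the exponent. We ask the corresponding question for general graphs, where the exponent is tied to the approximation ratio in much the same way.

Factor 2 is cheap in this setting. Mehlhorn [16] achieves it for Steiner Tree in $O(m+n\log n)$ time. The primal-dual algorithm for Steiner Forest [1, 13] runs in near-linear time at an arbitrarily small loss in the ratio [9]. The best ratios are far more expensive. The $(\ln4+\varepsilon)$-approximations for Steiner Tree [6, 18] inspect all sets of $2^{\Theta(1/\varepsilon)}$ terminals, and the $1.994$-approximation for Steiner Forest of Gupta and Traub [14] performs a similar enumeration.

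Our main result is that the best known ratio for Steiner Tree can be reached with an exponent arbitrarily close to 1.

**Theorem 1.** *For all fixed $\varepsilon,\gamma>0$, Steiner Tree has a randomized $(\ln4+\varepsilon)$-approximation algorithm with a runtime of $O(m^{1+\gamma})$.*

Steiner Forest poses further difficulties, since the terminals cannot be paired arbitrarily. We reduce it to a refined version of Theorem 1 and to a batched shortest-path problem. This improves both the runtime and the ratio of [14].

**Theorem 2.** *For every fixed $\gamma>0$, Steiner Forest has a randomized $1.99$-approximation algorithm with a runtime of $O((m+|D|)^{1+\gamma})$.*

Ratios and runtimes hold in expectation. The hidden constants depend on $\varepsilon$ and $\gamma$ and are very large, so we make no claim of practicality. The gain in the ratio for forests is small, and we leave open whether $\ln4+\varepsilon$ is achievable for that problem.

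### 1.1 Overview of Techniques

**Steiner Tree.** We build on the local search of Traub and Zenklusen [18], which repeatedly inserts a tree on a few terminals, called a component, so as to decrease a potential. We face two obstacles: there are too many components to list, and each insertion makes little progress. We therefore insert many components at once, and finish in $O(\log n)$ rounds.

The benefit of a component depends on where all its terminals lie in the current solution, and different components compete for the same benefit. We remove both dependencies by randomly coloring the clusters of the current solution. What remains is to pack copies of one constant-size template, subject to constraints on individual leaves and edges. A maximal packing suffices, because losing a constant factor here affects only the number of rounds. After adding a hopset, every edge of the template corresponds to a constant number of graph edges, and a maximal packing can be found by a linear-time deletion process.

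**Steiner Forest.** We follow the outline of Ahmadi et al. [2] and Gupta and Traub [14], and return the best of three solutions. The first comes from growing moats for slightly longer than necessary. The moats divide the terminals into classes, and for the second solution we solve one Steiner Tree instance per class. Here we use that our tree algorithm performs better on trees of large diameter. As a consequence, the only remaining bad case is a tree that is essentially a path between the ends of a demand.

The third solution buys such paths. This seems to require nearly exact distances for $|D|$ given pairs, which we do not know how to compute in almost-linear time. However, we only need the union of the paths to be cheap. Where many searches would overlap, we place a hub and divide the cost of connecting it among the nearby terminals. The remaining searches overlap little and can be run explicitly.

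### 1.2 Related work

Zelikovsky [19] was the first to beat factor 2 for Steiner Tree. Later improvements led to $1.55$ [17] and to the ratio $\ln4+\varepsilon$ of Byrka et al. [6], who introduced witness trees. The potential and the exchange step in Section 4.1 are those of [18]. Our contribution is the batched search in Sections 3 and 4.2, which uses color coding [3] and the hopsets of Elkin and Neiman [11].

For Steiner Forest, Ahmadi et al. [2] broke the factor 2, with a ratio of about $2-10^{-11}$. Budgeted moat growing, the classes (called actively connected sets) and the purchase of paths (called autarkic pairs) originate in their work. Gupta and Traub [14] simplified these ideas. Lemma 13 and the deletion argument in Lemma 18 are variants of their lemmas on contractions and on autarkic pairs. What we add is the reduction to Steiner Tree, an analysis through diameters that needs no autarkic triples, and the batched path computation.

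Approximation schemes are known for restricted inputs. They include a near-linear time scheme for planar Steiner Forest [10] and a recent scheme for Steiner Tree in minor-free graphs [15]. Chen, Khanna and Tan [7] estimate the cost of a Steiner tree within a factor below 2 using $o(n^2)$ distance queries, which is a different model from ours.

## 2 Preliminaries

We assume that $G$ is connected and that arithmetic on weights takes unit time. We write $\operatorname{cost}(F)$ for the weight of a subgraph $F$, $\operatorname{dist}$ for the shortest-path distance, and $\mathrm{OPT}$ for the optimum. Runtimes hide constants depending on the accuracy parameters and on $\gamma$. Since $\gamma$ is arbitrary, we absorb logarithmic factors into it and call the resulting bounds *almost linear*. Let $H(\mu)=1+\frac12+\dots+\frac1\mu$ and $H(0)=0$.

A family of trees *connects* $R$ if their terminal sets form a connected hypergraph on $R$. If the edges lighter than $\tau$ in a connected graph form $N(\tau)$ connected components, then a minimum spanning tree has weight
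$$\int_0^\infty (N(\tau)-1)\,d\tau. \tag{1}$$

We use the following three results.

**Theorem 3** (Mehlhorn [16]). *Given $X\subseteq V$, a minimum spanning tree of $X$ under $\operatorname{dist}$ can be computed in $O(m+n\log n)$ time. Its weight is at most twice that of a cheapest tree containing $X$. Within the same time, any subset of its edges can be replaced by a union of shortest paths in $G$.*

**Theorem 4** (Borchers and Du [5]). *Let $k\ge2$, and let $T$ be a tree in a metric space that contains a terminal set $X$. There is a family of trees in this space that connects $X$ and has total length at most $(1+1/\lfloor\log_2k\rfloor)\operatorname{cost}(T)$. Each of them has at most $k$ terminals, which are its leaves. The trees may use several copies of the same point.*

**Theorem 5** (Elkin and Neiman [11]). *For all fixed $\varepsilon,\gamma>0$ there is a constant $\beta$ with the following property. In expected time $O(m^{1+\gamma})$ one can add edges to $G$ without decreasing any distance, so that any two vertices $v,v'$ are joined by a path with at most $\beta$ edges and length at most $(1+\varepsilon)\operatorname{dist}(v,v')$.*

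Let $G^+$ be the resulting graph and $m^+$ its number of edges. For a *unit* $u>0$, round every weight of $G^+$ up to a multiple of $u$. Let $d_u(v,v')$ be the least rounded length of a $v$–$v'$ walk with at most $\beta$ edges. Then
$$\operatorname{dist}(v,v')\le d_u(v,v')\le(1+\varepsilon)\operatorname{dist}(v,v')+\beta u. \tag{2}$$

## 3 Packing trees of constant size

This section provides the subroutine on which both algorithms rest.

**Definition 6.** Fix a unit $u$. A *template* is a rooted tree $P$ with the following data:

1. a bound $b(f)\in\{0,u,\dots,Bu\}$ for every edge $f$,
2. an allowed set $X_x\subseteq V$ for every node $x$, which is $V$ unless stated otherwise, and
3. a nonempty set of non-root leaves, called *sources*, with a partition of $X_x$ into *blocks* for each source $x$.

A *copy* is a map $\varphi:V(P)\to V$ such that $\varphi(x)\in X_x$ for every node $x$ and $d_u(\varphi(x),\varphi(y))\le b(xy)$ for every edge $xy$. Two copies *conflict* if they map some source into the same block. A *packing* is a set of pairwise non-conflicting copies.

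**Lemma 7.** *If $|V(P)|$ and $B$ are constants, a maximal packing can be computed in $O(m^+)$ time. If there are $p$ sources, its size is at least $1/p$ times that of any packing.*

*Proof.* We maintain two kinds of states.

- A state $(x,v)$, for a node $x$ and a vertex $v$, is *viable* if $v\in X_x$ and $(y,v,\beta,b(xy))$ is viable for every child $y$ of $x$. If $x$ is a source, we also require that the block of $v$ is unused.
- A state $(y,v,h,b)$, with $0\le h\le\beta$ and $b\in\{0,u,\dots,Bu\}$, is *viable* if $(y,v)$ is viable, or if $h\ge1$ and $(y,v',h-1,b-a)$ is viable for some edge $vv'$ of $G^+$ with rounded weight $a\le b$.

These dependencies form an acyclic network of size $O(m^+)$. By induction, $(x,v)$ is viable exactly if the subtree at $x$ has a copy that maps $x$ to $v$ and avoids all used blocks.

Each state of the second kind stores its viable alternatives in a doubly linked list. While the root has a viable state, we extract a copy in constant time by following these lists. We then mark its blocks as used and propagate the loss of viability. A state loses viability at most once, and there are at most $n$ extractions, so the total time is $O(m^+)$. The final packing is maximal.

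Every copy in another packing conflicts with one of ours. Each of ours conflicts with at most $p$ of those copies, which gives the size bound. ∎

## 4 An almost-linear time algorithm for Steiner Tree

We prove a statement stronger than Theorem 1, which we will need for forests. For a tree $T$ in $G$, let $\Delta(T)$ be the largest length of a path of $T$ between two terminals, and define
$$\operatorname{val}(T)=\min\Big\{\ln4\cdot\operatorname{cost}(T),\ \tfrac32\operatorname{cost}(T)-\tfrac12\Delta(T)\Big\}.$$

**Theorem 8.** *For every fixed $\varepsilon>0$ there is an almost-linear time algorithm for Steiner Tree with the following guarantee. For every family $\mathcal T$ of trees that connects $R$, the expected cost of its output is at most $(1+\varepsilon)\sum_{T\in\mathcal T}\operatorname{val}(T)$.*

Theorem 1 follows by letting $\mathcal T$ consist of an optimal tree. We first describe the potential, and then show how to decrease it substantially in a single round. Throughout, $k=2^{\lceil1/\varepsilon\rceil}$.

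### 4.1 Components and their potential

A *component* $C$ is an abstract tree with at most $k$ leaves and $2k$ edges. Its nodes are mapped to $V$ and its leaves to $R$. Each edge $f$ has a length $\ell(f)$ that is at least the distance between the images of its ends.

A component also carries a *witness tree*, which is a spanning tree on its leaves. Each witness edge stands for the path of $C$ between its ends. If $\mu(f)$ of these paths contain $f$, we set
$$\operatorname{pot}(C)=\sum_f\ell(f)H(\mu(f)).$$

**Lemma 9.** *For every family $\mathcal T$ of trees connecting $R$, there is a family $\mathcal C^\star$ of components connecting $R$ whose total potential $P^\star$ is at most $(1+O(\varepsilon))\sum_{T\in\mathcal T}\operatorname{val}(T)$.*

*Proof.* Apply Theorem 4 to each $T\in\mathcal T$, in the path metric of $T$ itself. Suppress nodes of degree 2 and make the components binary using edges of length 0. Their total length is at most $(1+\varepsilon)\operatorname{cost}(T)$. We give one choice of witness trees for each term in $\operatorname{val}(T)$.

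The first choice is from [6]. Root a component at a leaf, and let each internal node pick one of its two child edges at random. The *leader* of a node is the leaf reached from it along picked edges. For every internal node, join the leaders of its two children. Also join the root to the leader of its child. Then $\mu(f)-1$ is the number of consecutive picked edges starting at $f$ and going upwards. Hence
$$\mathbb E[H(\mu(f))]=\sum_{j\ge1}\frac{\Pr[\mu(f)\ge j]}{j}\le\sum_{j\ge1}\frac{2^{1-j}}{j}=\ln4.$$

For the second choice, take two leaves $s,t$ of a component. List the leaves in a depth-first order that starts at $s$ and ends at $t$, and join consecutive leaves. Edges on the $s$–$t$ path have $\mu=1$, and all others have $\mu=2$. The potential is therefore $3/2$ times the length, minus half the length of this path.

The two terminals attaining $\Delta(T)$ are linked by a chain of distinct components. In each of these, let $s,t$ be the leaves where the chain enters and leaves, and choose $s,t$ arbitrarily elsewhere. By the triangle inequality, the chosen paths have total length at least $\Delta(T)$. ∎

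A *configuration* is a set of components in which some witness edges are *live*, such that the live edges form a spanning tree $W$ of $R$. Components without live edges are discarded. Within a configuration, $\mu(f)$ counts only live edges. Its *potential* is $\Psi=\sum_f\ell(f)H(\mu(f))$, and its *cost* is $c=\sum_{f:\mu(f)\ge1}\ell(f)\le\Psi$.

Give each live edge the weight $\sum_f\ell(f)/\mu(f)$, summed over its path. Then $W$ has total weight $c$. A *$\tau$-cluster* is a connected component of the edges of $W$ lighter than $\tau$, and $N(\tau)$ is the number of $\tau$-clusters.

For a set $\mathcal K$ of new components, merge any $\tau$-clusters that contain leaves of a common member of $\mathcal K$. Let $N_{\mathcal K}(\tau)$ be the number of resulting sets, and define
$$\operatorname{gain}(\mathcal K)=\int_0^\infty\big(N(\tau)-N_{\mathcal K}(\tau)\big)\,d\tau.$$

**Lemma 10.** *Given $\mathcal K$ with $|\mathcal K|\le n$, we can compute in $O(n\log n)$ time a configuration of potential at most $\Psi+\sum_{C\in\mathcal K}\operatorname{pot}(C)-\operatorname{gain}(\mathcal K)$.*

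*Proof.* Add the witness edges of $\mathcal K$ to $W$ with weight 0, and declare the edges of a minimum spanning tree live. By (1), the removed old edges have total weight $\operatorname{gain}(\mathcal K)$. Since $H(\mu)-H(\mu-j)\ge j/\mu$, their removal decreases the potential by at least this amount. Each new component adds at most its own potential. ∎

### 4.2 Inserting many components at once

We start from the minimum spanning tree of $R$ given by Theorem 3, with one component per edge. Its weight $M$ is the initial potential, and $M\le2\,\mathrm{OPT}\le2P^\star$. The *levels* are the numbers $(1+\varepsilon)^i\varepsilon M/n$, for integers $i\ge0$, that are at most $M$. There are $O(\log n)$ of them.

**Lemma 11.** *There are a constant $\delta>0$ and a randomized $O(m^++n\log n)$ time procedure that updates any configuration with $\Psi\le M$ as follows. The potential never increases, and its expected decrease is at least*
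$$\frac{\delta}{\log n}\Big((1-3\varepsilon)c-(1+3\varepsilon)P^\star\Big).$$

*Proof.* We describe the procedure, show that every copy it inserts is useful, and then show that it finds enough copies.

**The procedure.** For a level $\pi$, let its *window* be the set of levels in $[\varepsilon\pi/k,\pi]$, and let its unit be $u=\varepsilon\pi/(2k^2\beta)$. A *type* consists of:

- a level $\pi$;
- an abstract tree with at most $k$ leaves and $2k$ edges, together with a witness tree;
- for every edge, a length that is a multiple of $u$ and at most $k\pi$;
- a leaf called the *sink*, and $p\ge1$ other leaves called *sources*;
- for each source $j\in\{1,\dots,p\}$, a level $\tau_j$ in the window.

The *profit* of a type is $\sum_j\tau_j$ minus the potential of its tree. A window contains at most $\Lambda=O(1)$ levels, so there are $O(\log n)$ types.

Choose a type of positive profit uniformly at random. For every level $\tau$ in its window, color each $\tau$-cluster independently and uniformly from $\{0,\dots,p\}$. Form a template rooted at the sink, with the edge lengths as bounds, and with the following allowed sets.

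- The sink may be any terminal whose clusters have color 0 at all levels of the window.
- Source $j$ may be any terminal whose clusters have color $j$ at all window levels up to $\tau_j$. Two such terminals lie in the same block if they share a $\tau_j$-cluster.
- Every other leaf may be any terminal.

Compute a maximal packing $\mathcal K$ by Lemma 7. By (2), each copy is a component with the edge lengths of the type. Insert $\mathcal K$ using Lemma 10.

**Every copy is useful.** Fix $0<\tau\le\pi$, and let $\tau'$ be the least window level with $\tau'\ge\tau$. Consider all sources $j$ with $\tau_j\ge\tau$, over all copies in $\mathcal K$. Their $\tau'$-clusters are pairwise distinct. For different $j$ the colors differ, and for equal $j$ the blocks differ. None of these clusters contains a sink, because sinks have color 0.

The same statements hold for the finer $\tau$-clusters. Each of these source clusters is merged with a cluster containing a sink, so $N(\tau)-N_{\mathcal K}(\tau)$ is at least their number. Integrating gives $\operatorname{gain}(\mathcal K)\ge|\mathcal K|\sum_j\tau_j$. Thus the potential decreases by at least $|\mathcal K|$ times the profit.

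**There are enough copies.** Order the terminals by exploring $\mathcal C^\star$ from an arbitrary first terminal. In each step, take a component that has both a discovered and an undiscovered leaf. Call one discovered leaf its sink, and append its undiscovered leaves, called its *children*, to the order. Every terminal but the first is a child of exactly one component and comes after the sink of that component.

For each child $v$, let $\omega_v$ be the largest $\tau$ such that $v$ is the first terminal of its $\tau$-cluster. Each cluster has exactly one first terminal, so (1) gives $\sum_v\omega_v=c$. Let $\tau(v)$ be the largest level that is at most $\omega_v$. Children with no such level contribute at most $\varepsilon M$ to the sum, and we ignore them.

We assign a type to each $C\in\mathcal C^\star$ that has a remaining child. Let $\pi_C$ be the largest $\tau(v)$ among its children. Its sources are the children with $\tau(v)\ge\varepsilon\pi_C/k$, each with level $\tau(v)$. The other children have levels summing to at most $\varepsilon\pi_C$.

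Replace each edge length of $C$ by the $d_u$-distance between its ends. By (2), the potential becomes at most
$$(1+\varepsilon)\operatorname{pot}(C)+2k\cdot H(k)\cdot\beta u\le(1+\varepsilon)\operatorname{pot}(C)+\varepsilon\pi_C.$$
Since $\sum_C\pi_C\le c$, the resulting profits sum to at least
$$(1-\varepsilon)c-\varepsilon M-2\varepsilon c-(1+\varepsilon)P^\star\ \ge\ (1-3\varepsilon)c-(1+3\varepsilon)P^\star. \tag{3}$$
Discard the components whose profit is not positive. This does not decrease the sum. All remaining edge lengths are below $k\pi_C$, so the types are valid.

Now condition on the chosen type, and let $C$ be a component of that type. At a level $\tau\le\tau_j$, source $j$ is first in its cluster. That cluster therefore contains neither the sink of $C$ nor another source $j'$ with $\tau\le\tau_{j'}$. Hence the colors that $C$ needs in order to be a copy are consistent. There are at most $k\Lambda$ of them, so $C$ is a copy with probability at least $k^{-k\Lambda}$.

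Two such copies do not conflict, because their $j$-th sources are distinct terminals that are both first in their $\tau_j$-clusters. By Lemma 7, $\mathbb E|\mathcal K|$ is at least $k^{-k\Lambda-1}$ times the number of components of this type. Averaging over the $O(\log n)$ types and applying (3) proves the lemma. ∎

*Proof of Theorem 8.* Build $G^+$, run $\lceil2\log n/(\delta\varepsilon)\rceil$ rounds of Lemma 11, and keep the cheapest configuration seen. The potential is nonnegative and starts at $M\le2P^\star$. Hence the expectation of $(1-3\varepsilon)c-(1+3\varepsilon)P^\star$, averaged over the rounds, is at most $\varepsilon P^\star$. The cheapest configuration thus has expected cost at most $(1+O(\varepsilon))P^\star$.

Its edges with $\mu\ge1$ form a connected graph on a vertex set $X\supseteq R$. Applying Theorem 3 to $X$ gives a connected subgraph of $G$ of no larger cost. The claim follows from Lemma 9 after rescaling $\varepsilon$. ∎

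## 5 An almost-linear time algorithm for Steiner Forest

We compute three solutions $F_0,F_1,F_2$ and return the cheapest. Section 5.1 describes the moats and $F_0$, Section 5.2 obtains $F_1$ from Steiner trees, and Section 5.3 obtains $F_2$ by buying paths.

Let $\kappa=0.012$. Let $\eta>0$ be a sufficiently small constant with $1/\eta$ an integer. The constants in terms written $O(\eta)$ are absolute. Fix an optimal forest $F^\star$. The *degree* of a vertex set is the number of edges of $F^\star$ leaving it.

### 5.1 Growing moats

We grow a forest over time $\tau\ge0$, starting with no edges. In this section, *clusters* are the connected components of this forest. Initially the terminals are *active* and all other vertices are inactive.

Each active cluster adds load at unit rate to every edge leaving it. When the load of an edge between two clusters reaches its weight, we add the edge to the forest, and the merged cluster is active. Ties are processed one edge at a time.

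Each cluster has a *budget*, initially 0, and budgets are added when clusters merge. An active cluster is of one of three kinds:

- It is *separating* if it contains exactly one end of some demand. Its budget then grows at rate $\kappa$.
- It is *extending* if it is not separating and has a positive budget. Its budget then decreases at rate 1.
- Otherwise it is *idle*.

Idle clusters are deactivated at the *checkpoints* $\tau_i=(1+\eta)^i\eta L_0/n$, for $i\ge0$. Here $L_0$ is the least weight such that the edges of weight at most $L_0$ satisfy all demands. Thus $L_0\le\mathrm{OPT}\le nL_0$.

The *measure* of a collection of active clusters is their number integrated over time. Let $Y$ be the measure of the separating clusters. Write $Y=Y_1+Y_2$, where $Y_1$ counts those of degree 1 and $Y_2$ those of degree at least 2. Loads never exceed weights, so $Y_1+2Y_2\le\mathrm{OPT}$.

**Lemma 12.** *The extending clusters have measure $\kappa Y$, and the idle clusters have measure $O(\eta)\mathrm{OPT}$. The process ends after $O(\log n)$ checkpoints and can be simulated in almost-linear time.*

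*Proof.* Let $a(\tau)$ be the number of active clusters that are not idle. Each of them contains such a cluster at every earlier time, so $a$ is nonincreasing. Since only earned budget is spent, $\int a\le(1+\kappa)Y$.

For $\tau\in[\tau_i,\tau_{i+1})$, the number of active clusters is at most $a(\tau_i)\le a(\tau/(1+\eta))$. The measure before $\tau_0$ is at most $\eta L_0$. So the idle clusters have measure at most $\eta\int a+\eta L_0$. The total measure, and hence the finishing time, is $O(\mathrm{OPT})$. This bounds the number of checkpoints. At the end all budgets are spent, so the extending clusters have measure exactly $\kappa Y$.

No cluster is deactivated between checkpoints. To simulate such a period, contract the clusters, subtract the loads from the weights, and run Dijkstra's algorithm from all active clusters. An inactive cluster is absorbed after a time equal to its distance $d(\cdot)$. An edge $vv'$ of remaining weight $\ell$ between two different search regions becomes tight after time $(d(v)+\ell+d(v'))/2$. We process these events in sorted order. The demands between clusters are kept in dictionaries, always merging the smaller into the larger. ∎

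For an edge set $B$, let $N_B(\tau)$ be the number of connected components of $B$ together with the forest at time $\tau$ that contain an active cluster.

**Lemma 13.** *Given $B$, we can compute in almost-linear time a feasible solution of cost at most $\operatorname{cost}(B)+2\int_0^\infty N_B(\tau)\,d\tau$.*

*Proof.* Contract $B$. Scan the edges of the final forest in the order in which they were added, and keep those that close no cycle. Then delete all kept edges that lie on no demand's path. Let $F$ be the remaining edges. The set $B\cup F$ is feasible, and $\operatorname{cost}(F)$ equals the total load on $F$.

At time $\tau$, regard the connected components of $B$ and the current forest as nodes. The edges of $F$ added after $\tau$ form a forest on these nodes. A node with no active cluster separates no demand, so it is not a leaf. Hence the degrees of the nodes with an active cluster sum to at most $2N_B(\tau)$. This bounds the rate at which $F$ is loaded. ∎

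Taking $B=\emptyset$ gives a solution $F_0$ with
$$\operatorname{cost}(F_0)\le2(1+\kappa)Y+O(\eta)\mathrm{OPT}. \tag{4}$$
If the process is run with $\kappa=0$, the same argument gives a $(2+O(\eta))$-approximation.

### 5.2 A solution made of Steiner trees

When a cluster is deactivated, its terminals that were never deactivated before form a *class* $A$. We denote the cluster by $Z_A$ and the checkpoint by $t_A$. Both ends of a demand lie in the same class. In an active cluster $S$, the terminals not yet deactivated all belong to one class $A$, and we say that $S$ is *of class* $A$. Then $S\subseteq Z_A$, and every demand separated by $S$ has its ends in $A$.

For each class $A$, we form a Steiner Tree instance with terminal set $A$ on the graph $G[Z_A]$. Whenever two active clusters of class $A$ merged at a time $\tau$, we add a *virtual edge* of weight $2\tau$ between a terminal of $A$ in each. For $\tau<t_A$, the virtual edges of weight at most $2\tau$ connect exactly those terminals of $A$ that share a cluster at time $\tau$.

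Solve each instance by Theorem 8 with accuracy $\eta$, and let $S_A$ be the result. Let $B$ consist of all non-virtual edges of these solutions, and obtain $F_1$ from Lemma 13. The sets $Z_A$ belonging to one checkpoint are disjoint. So the instances have total size $O(m\log n)$, and the runtime is almost linear.

At a time $\tau<t_A$, class $A$ contributes to $N_B(\tau)$ at most one plus the number of virtual edges of $S_A$ heavier than $2\tau$. Integrating, we get
$$\operatorname{cost}(F_1)\le\sum_A\big(\operatorname{cost}(S_A)+2t_A\big). \tag{5}$$

To bound (5), we extract trees for each class from $F^\star$. A connected component of $F^\star$ is *confined to* $A$ if it lies inside $Z_A$ and contains a terminal of $A$. This holds for at most one class, since the sets $Z_A$ are laminar and contain no terminal of a later class. For each confined component, take the minimal subtree containing its terminals of $A$. Let $\mathcal T$ be the family of these subtrees. For $T\in\mathcal T$, we measure $\Delta(T)$ between terminals of its class, and we put $\Delta=\sum_{T\in\mathcal T}\Delta(T)$.

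An active cluster of class $A$ is *open* if it meets a connected component of $F^\star$ that has a vertex outside $Z_A$. Let $U_1$ and $U_2$ be the measures of the open separating clusters of degree 1 and of degree at least 2, respectively.

**Lemma 14.** *We have $Y_1+2Y_2+2\kappa(U_1+U_2)\le\mathrm{OPT}$ and $\sum_{T\in\mathcal T}\operatorname{cost}(T)\le\mathrm{OPT}-U_1$.*

*Proof.* Budget only passes from a cluster to larger clusters of the same class, and these are open if the smaller one is. So the clusters that are not open spend at most what they earn. All budget is eventually spent, and therefore the open clusters spend at least what they earn. Thus the open extending clusters have measure at least $\kappa(U_1+U_2)$.

Such a cluster has positive degree and separates no demand. Every edge of $F^\star$ lies on the path of some demand, so the degree is at least 2. Summing the loads on $F^\star$ gives the first inequality.

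Now let $S$ be an open cluster of class $A$ and degree 1, and let $e$ be the edge of $F^\star$ leaving it. The component of $F^\star$ containing $e$ is the one that leaves $Z_A$. If it is confined to a class $A'$, then $Z_A\subsetneq Z_{A'}$, and so $S$ contains no terminal of $A'$. One side of $e$ in this component lies inside $S$. Hence $e$ belongs to no tree of $\mathcal T$. Such edges carry total load at least $U_1$, which gives the second inequality. ∎

At time $\tau$, link two active clusters of class $A$ if both contain terminals of $A$ from the same tree of $\mathcal T$ of that class. We call the resulting connected sets of clusters *groups*. A group is *sealed* if all its clusters are separating and none is open. Let $\Gamma$ be the number of sealed groups, integrated over time.

**Lemma 15.** *The solution $F_1$ satisfies*
$$\mathbb E[\operatorname{cost}(F_1)]\le\tfrac32(\mathrm{OPT}-U_1)-\tfrac12\Delta+2(\kappa Y+U_1+U_2+\Gamma)+O(\eta)\mathrm{OPT}. \tag{6}$$

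*Proof.* Let $g_A(\tau)$ be the number of groups of class $A$. By (1), the trees of $\mathcal T$ of class $A$ can be completed to a family connecting $A$ using virtual edges of total weight $2\int_0^{t_A}(g_A(\tau)-1)\,d\tau$. For a single edge between terminals, $\operatorname{val}$ equals its weight. Theorem 8 and (5) give
$$\mathbb E[\operatorname{cost}(F_1)]\le(1+\eta)\Big(\tfrac32\sum_{T\in\mathcal T}\operatorname{cost}(T)-\tfrac12\Delta+2\sum_A\int_0^{t_A}g_A(\tau)\,d\tau\Big).$$
A group that is not sealed contains an extending, an idle, or an open separating cluster. The claim now follows from Lemmas 12 and 14. ∎

A sealed group is a *clean pair* if it consists of exactly two clusters, both of degree 1. Let $\Gamma_2$ be the number of clean pairs, integrated over time.

**Lemma 16.** *We have $\Delta\ge2\Gamma$ and $3\Gamma-\Gamma_2\le(Y_1-U_1)+2(Y_2-U_2)$.*

*Proof.* Consider a sealed group at time $\tau$, and a demand separated by one of its clusters. This cluster is not open, so the demand lies in a tree $T\in\mathcal T$ of the same class. Its other end is therefore in another cluster of the group. In particular, every sealed group has at least two clusters.

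The two ends were in distinct active clusters at all times up to $\tau$. The path between them in $T$ thus carries load at least $2\tau$, so $\Delta(T)\ge2\tau$. Distinct groups give distinct trees. Hence at most $|\{T:\Delta(T)\ge2\tau\}|$ groups are sealed at time $\tau$, and integration gives $\Gamma\le\Delta/2$.

For the second inequality, count each cluster of degree 1 once and each cluster of larger degree twice. A clean pair counts 2, and every other sealed group counts at least 3. ∎

### 5.3 A solution that buys paths

We first show how to connect many pairs at nearly their true distances, in an amortized sense.

**Lemma 17.** *Suppose we are given $O(|D|)$ vertex pairs $(s_i,t_i)$, with caps $L_i>0$ that lie within a factor $n^{O(1)}$ of each other. In almost-linear time we can compute estimates $\tilde d_i\in[0,\infty]$ with the following properties.*

1. *If $\operatorname{dist}(s_i,t_i)\le L_i$, then $\tilde d_i\le\operatorname{dist}(s_i,t_i)+O(\eta)L_i$.*
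2. *Given a set $I$ of indices with finite estimates, we can compute in almost-linear time a subgraph that connects all pairs in $I$ and costs at most $\sum_{i\in I}\tilde d_i+O(\eta)\sum_iL_i$.*

*Proof.* We treat each of the $O(\log n)$ ranges $(L/2,L]$ of caps separately. Let $X$ be the set of ends of the pairs in one range.

**Choosing hubs.** Put $h=\eta L/2$ and $K=\eta^{-2}$. For each $r\in\{0,h,2h,\dots,L\}$ we perform a separate run, which starts with all of $X$ unmarked.

Use the unit $u=h/(2\beta)$ and a hopset of accuracy $\eta/4$. By (2), $\operatorname{dist}(v,v')\le r$ then implies $d_u(v,v')\le r+h$. Repeat the following step $O(K\log n)$ times. Color the unmarked elements of $X$ randomly with $K$ colors. Take as template a star with $K$ sources and edge bounds $r+h$, where source $j$ may be any unmarked element of color $j$, and blocks are singletons. Compute a maximal packing, mark its leaves, and declare its centers to be *hubs*.

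Suppose a vertex $v$ has at least $CK\log n$ unmarked elements within distance $r$, for a large constant $C$. With high probability, every color receives at least a $1/(2K)$ fraction of them. By maximality, those of some color all become marked. So after the run, with high probability, every vertex has $O(\log n)$ unmarked elements within distance $r$. Every marked element is within distance $r+h$ of a hub.

Let $Q$ be the set of hubs from all runs. Each run creates at most $|X|/K$ hubs, so $|Q|=O(\eta)|X|$.

**Exploring balls.** For $x\in X$, compute $q(x)=\operatorname{dist}(x,Q)$ and a nearest hub. Let $B_x$ consist of $x$ and all vertices within distance $\min\{L,q(x)-\eta L\}$ of $x$.

Suppose $v\in B_x\setminus\{x\}$, and let $r$ be $\operatorname{dist}(x,v)$ rounded up to a multiple of $h$. Then $r+h<q(x)$, so $x$ remained unmarked in run $r$. Hence, with high probability, every vertex lies in $O(\log n)$ balls. We can therefore compute all balls by truncated Dijkstra searches in almost-linear expected time.

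**Estimates.** Compute a minimum spanning tree of $Q$ by Theorem 3, and delete its edges longer than $3L$. The remaining *hub forest* costs at most $3L|Q|=O(\eta)\sum_iL_i$. Hubs at distance at most $3L$ lie in the same tree of this forest.

For a pair $(s,t)$, the estimate is the minimum of the following values, or $\infty$ if there are none:

- the length of the walk from $s$ through an edge $vv'$ to $t$, along shortest paths, for each edge with $v\in B_s$ and $v'\in B_t$;
- $q(s)+q(t)$, provided that the hubs of $s$ and $t$ lie in the same tree of the hub forest.

Values of the first kind are found by trying, for every edge, all $O(\log^2n)$ pairs of balls containing its ends.

Let $d=\operatorname{dist}(s,t)\le L$. If $q(s)+q(t)\ge d+2\eta L$, then some edge of a shortest $s$–$t$ path goes from $B_s$ to $B_t$, and the estimate is at most $d$. Otherwise, the two hubs are at distance at most $2d+2\eta L\le3L$, and the estimate is at most $d+2\eta L$. This proves property 1.

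For property 2, buy the hub forest and the paths that define the estimates of the pairs in $I$. To compute their union, follow parent pointers in the search trees and stop at entries already visited. This takes time linear in the total size of the search trees. ∎

A *bundle* is the nonempty set of all demands between two distinct clusters at some time. As clusters merge, bundles are united or disappear. They therefore form a laminar family of size $O(|D|)$.

A bundle is *isolated* at time $\tau$ if its two clusters separate no other demand. Let $y(\sigma)$ be twice the total time during which the bundle $\sigma$ is isolated. Then $\sum_\sigma y(\sigma)\le Y$. The family and the values $y(\sigma)$ can be read off the dictionaries of Lemma 12, since a bundle is isolated exactly when it is the only entry of both its clusters.

Discard the bundles with $y(\sigma)<\eta L_0/|D|$. For each other bundle, choose one of its demands as *representative*, and apply Lemma 17 to the representatives with caps $2y(\sigma)$. By dynamic programming on the laminar family, find pairwise disjoint bundles $\mathcal I$ that maximize
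$$\Pi=\sum_{\sigma\in\mathcal I}\big(2y(\sigma)-\tilde d_\sigma\big).$$
Connect their representatives using Lemma 17 and contract the bought edges. Solve the remaining instance with the $(2+O(\eta))$-approximation from Section 5.1. The result is $F_2$.

**Lemma 18.** *The solution $F_2$ satisfies*
$$\operatorname{cost}(F_2)\le2\,\mathrm{OPT}+2Y_2-4\Gamma_2+\Delta+O(\eta)\mathrm{OPT}. \tag{7}$$

*Proof.* We first bound the optimum of the contracted instance. Consider a bundle $\sigma\in\mathcal I$ at a time when it is isolated. If one of its two clusters has degree 1, put the edge of $F^\star$ leaving that cluster into a set $E^-$. The demands whose paths in $F^\star$ use this edge are exactly those of $\sigma$. Counting loads gives
$$\operatorname{cost}(E^-)\ge\sum_{\sigma\in\mathcal I}y(\sigma)-Y_2.$$

We claim that $F^\star-E^-$ is feasible after the contraction. A demand whose path uses an edge of $E^-$ belongs to a unique $\sigma\in\mathcal I$. Its path uses exactly the same edges of $E^-$ as the path of the representative of $\sigma$. Since $F^\star$ is a forest, the two paths end in the same two connected components of $F^\star-E^-$. These components are joined by the edges bought for the representative. The claim follows, and thus
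$$\operatorname{cost}(F_2)\le2\,\mathrm{OPT}+2Y_2-\Pi+O(\eta)\mathrm{OPT}.$$

It remains to bound $\Pi$ from below. As shown in Lemma 16, every demand separated by a cluster of a clean pair has its other end in the second cluster. So these demands form an isolated bundle. They all use the same edge of $F^\star$, and hence lie in one tree $T\in\mathcal T$.

All terminals of $T$ in its class lie in the two clusters. The bundle therefore consists of all demands of $T$ in this class whose ends are still in different clusters. These demands become satisfied simultaneously. Consequently, $T$ gives the same bundle $\sigma_T$ at all times at which it belongs to a clean pair.

Let $x_T$ be the total duration of these times, so that $\sum_Tx_T=\Gamma_2$. The bundles $\sigma_T$ are pairwise disjoint, and $y(\sigma_T)\ge2x_T$. The ends of the representative of $\sigma_T$ are at distance at most $\Delta(T)$.

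Select the bundles $\sigma_T$ with $4x_T>\Delta(T)$. Their representatives are within their caps, so property 1 of Lemma 17 applies. The discarded bundles account for a loss of only $O(\eta)L_0$. Hence
$$\Pi\ge\sum_{T\in\mathcal T}\big(4x_T-\Delta(T)\big)-O(\eta)\mathrm{OPT}=4\Gamma_2-\Delta-O(\eta)\mathrm{OPT}.\qquad∎$$

We can now combine the three bounds.

*Proof of Theorem 2.* All three solutions are computed in almost-linear time. Let $F$ be the cheapest. Add (4), (6) and (7) with multipliers $19$, $10$ and $1$. Up to an additive $O(\eta)\mathrm{OPT}$, we obtain
$$30\,\mathbb E[\operatorname{cost}(F)]\le17\,\mathrm{OPT}+(38+58\kappa)Y+2Y_2+5U_1+20U_2+\big(20\Gamma-4\Delta-4\Gamma_2\big).$$
By Lemma 16, the last bracket is at most
$$12\Gamma-4\Gamma_2\le4(Y_1-U_1)+8(Y_2-U_2).$$
With $\kappa=0.012$, the right-hand side is therefore at most
$$17\,\mathrm{OPT}+42.696\,Y_1+48.696\,Y_2+U_1+12U_2.$$
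We have $U_2\le Y_2$ and $42.696\cdot2\kappa>1$. So Lemma 14 bounds this expression by
$$17\,\mathrm{OPT}+42.696\,(Y_1+2Y_2+2\kappa U_1)\le59.696\,\mathrm{OPT}.$$
Since $59.696/30<1.9899$, a sufficiently small constant $\eta$ gives $\mathbb E[\operatorname{cost}(F)]\le1.99\,\mathrm{OPT}$. ∎
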